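\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{problem}{Problem}

\newcommand{\FF}{\mathbb{F}}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\BDD}{\mathrm{BDD}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Cout}{C_{\mathrm{out}}}

\title{Decoding cyclic codes is as hard as decoding all linear codes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

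\begin{abstract}
Cyclic codes can be decoded efficiently up to the BCH bound. Gr\"obner bases and general error locator polynomials reach the true minimum distance, but at a cost that is not known to be polynomial. We prove that every linear code over a fixed finite field embeds in a cyclic code of polynomial length. The embedding is computed in deterministic polynomial time, and it multiplies the minimum distance and the distance of every word from the code by a common factor, up to $1\pm\eps$. Hence decoding cyclic codes up to half their minimum distance is equivalent to decoding all linear codes, with or without preprocessing. Together with known results for linear codes, this shows that the problem is NP-hard under randomized reductions, even at any fixed fraction of the minimum distance, and that the minimum distance of a cyclic code is NP-hard to approximate within a polynomial factor. We also show, with no complexity assumption, that there are cyclic codes of length $n$ for which every general error locator polynomial has at least $2^{n^c}$ monomials. The proof rests on a description of the words of small weight in a Reed--Muller code on the projective plane.
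\end{abstract}

\section{Introduction}\label{intro}

The true minimum distance of a cyclic code can be far larger than its BCH bound, which is as far as the classical decoder goes. Following Cooper \cite{Cooper}, a long line of work reaches the true distance by eliminating variables from the syndrome equations, see e.g.\ \cite{CRHT,OS,ABF}. Fitzgerald and Lax \cite{FL} brought this method to affine--variety codes, a class that contains every linear code.

General error locator polynomials were introduced by Orsini and Sala \cite{OS} for cyclic codes, and by Marcolla, Orsini and Sala \cite{MOS} for affine--variety codes. A locator is computed once for the code, and afterwards decoding amounts to evaluating it at the syndrome. The method is therefore fast when the locator is small. In \cite{MOS} small locators are not expected for arbitrary codes, but they are expected for some structured families, on the strength of the evidence from cyclic codes. The conjecture that all cyclic codes have sparse locators is discussed in \cite{COST}, where it is noted that it would give polynomial decoding of cyclic codes after preprocessing.

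For general linear codes much is known about hardness. Maximum-likelihood decoding is NP-hard \cite{BMT}, also with preprocessing \cite{BN}. Vardy \cite{Vardy} conjectured that decoding stays hard below half the minimum distance. After the partial result of \cite{DMS}, this was recently proved by Kudria and Luo \cite{KL} under randomized reductions. The codes in these reductions are not cyclic. The hardness results for Reed--Solomon codes \cite{GV,WZ} concern radii beyond half the distance. Wan \cite{Wan} proved that the shortest vector problem is NP-hard for cyclic lattices. Yardi and Pellikaan \cite{YP} showed that every linear code arises from a cyclic code by puncturing and shortening, but these operations do not preserve distances. To our knowledge, no NP-hardness result was available for decoding cyclic codes within half the minimum distance.

In this paper we show that, in the worst case, cyclicity does not help at all. Our main result (Theorem~\ref{main}) places any linear code inside a cyclic code of polynomial length, preserving its metric up to scale. The sections are arranged as follows.

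\begin{itemize}
\item[-] In Section~\ref{prelim} we fix the notation and state the known results that we use.
\item[-] In Section~\ref{plane} we view cyclic codes of length $Q^2+Q+1$ as codes on the projective plane. We introduce \emph{weighted lines}, the words that will stand for the coordinates of the given code, and we explain the plan of the construction.
\item[-] In Section~\ref{results} we show that the zeros of a cyclic code can make a weighted line compute any linear map over the prime field (Lemma~\ref{circuit}). We then state Proposition~\ref{structure}, by which all words of small weight in a suitable Reed--Muller code behave as sums of few weighted lines.
\item[-] Section~\ref{proof} contains the proof of Proposition~\ref{structure}.
\item[-] In Section~\ref{embedding} we prove the embedding theorem.
\item[-] In Section~\ref{decoding} we deduce that bounded distance decoding of cyclic codes is NP-hard under randomized reductions (Theorem~\ref{bdd}). We also show that small circuits for the locators of cyclic codes would give small decoders for all linear codes (Theorem~\ref{circuits}), and that locators with polynomially many monomials do not exist in general (Theorem~\ref{dense}).
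\item[-] In Section~\ref{families} we carry the hardness result over to codes defined by monomials on Hermitian curves.
\item[-] Section~\ref{conc} collects conclusions and open problems.
\end{itemize}

\section{Preliminaries}\label{prelim}

We fix a finite field $\FF_q$ of characteristic $p$. All constants and all polynomial bounds may depend on $q$. We write $\wt$ for the Hamming weight, $d(C)$ for the minimum distance of a code $C$, and $\dist(w,C)$ for the least weight in the coset $w+C$. The \emph{correction capability} of $C$ is $\lfloor (d(C)-1)/2\rfloor$.

\subsection{Cyclic codes and general error locator polynomials}

A cyclic code $C\subseteq\FF_q^n$ has \emph{primitive length} if $n+1$ is a power of $q$. In this case let $E=\FF_{n+1}$ and let $\alpha$ generate $E^*$. We regard words as functions $c:E^*\to\FF_q$, and we call $\alpha^j$ the \emph{location} of the position $j$. Put
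\[
s_a(c)=\sum_{\omega\in E^*}c(\omega)\,\omega^a .
\]
The \emph{complete defining set} of $C$ consists of the residues $a$ modulo $n$ such that $s_a$ vanishes on $C$. The values $s_a(c)$, for $a$ in this set, are the \emph{syndromes} of $c$. Let $S$ be a set of variables, one for each syndrome.

\begin{definition}[\cite{OS}]\label{locator}
Let $C$ have correction capability $t$. A polynomial $\mathcal L\in E[S,X]$, monic of degree $t$ in $X$, is a \textbf{general error locator polynomial} of $C$ if the following holds. When $S$ is evaluated at the syndromes of a word $c$ with $\wt(c)\le t$, the roots in $X$ are the locations of the nonzero entries of $c$, together with $0$ taken $t-\wt(c)$ times.
\end{definition}

In \cite{OS} the coefficients lie in $\FF_q$, and it is proved that such a polynomial always exists. By allowing coefficients in $E$ we only strengthen our lower bounds.

\subsection{Hardness results for linear codes}

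\begin{definition}
Let $0<\theta\le1/2$. An instance of $\BDD_\theta$ (\textbf{bounded distance decoding}) consists of a parity-check matrix $H$ of a code $C$, a vector $s$, and an integer $t\ge0$, with the promise that $t<\theta\, d(C)$. The question is whether some $w$ with $\wt(w)\le t$ satisfies $Hw=s$. The search version asks for this $w$ when it exists.
\end{definition}

The next two theorems are used only for the NP-hardness statements.

\begin{theorem}[\cite{KL}]\label{thmKL}
For every fixed $\FF_q$ and $0<\theta\le1/2$, the problem $\BDD_\theta$ is equivalent, under deterministic promise-preserving polynomial-time reductions, to satisfiability for circuits promised to have at most one satisfying input.
\end{theorem}

By \cite{VV}, the latter problem is NP-hard under randomized reductions (with one-sided error and inverse-polynomial success probability), and a polynomial-time algorithm for it implies $\mathrm{NP}=\mathrm{RP}$.

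\begin{theorem}\label{thmgap}
For every fixed $\FF_q$ and linear codes $C\subseteq\FF_q^m$, it is NP-hard under deterministic many-one reductions
\begin{enumerate}
\item to distinguish $d(C)\le t$ from $d(C)>m^{1/2}t$ \textup{(\cite[Theorem 1.6]{HS})};
\item to distinguish $\dist(w,C)\le t$ from $\dist(w,C)>m^{1/2}t$ \textup{(\cite{Song} for $q=2$, \cite{Gao} in general)}.
\end{enumerate}
\end{theorem}

\subsection{Some standard facts}

Apart from the reference given in Fact~\ref{weil}, the following can be found in \cite{LN} or are elementary linear algebra. We use the convention $0^0=1$.

\begin{fact}[Vandermonde]\label{vdm}
Let $\varphi$ be a nonzero function from a field $E$ to itself with at most $k$ nonzero values. Then the sums $\sum_u\varphi(u)u^a$, $0\le a<k$, are not all zero. If $\varphi(0)=0$, the same holds for any $k$ consecutive integer exponents.
\end{fact}

\begin{fact}\label{dualRS}
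Let $\FF_Q\subseteq E$ and $0\le k\le Q-2$. If $\varphi:\FF_Q\to E$ satisfies $\sum_u\varphi(u)u^a=0$ for $0\le a\le k$, then $\varphi$ is given by a polynomial of degree at most $Q-2-k$.
\end{fact}

\begin{fact}[Dedekind]\label{moore}
If $\gamma_1,\dots,\gamma_\mu$ is a basis of a finite field $K$ over a subfield, then the matrix $(\sigma(\gamma_e))_{\sigma,e}$, with $\sigma$ in the Galois group, is invertible.
\end{fact}

\begin{fact}\label{scalars}
Let $H$ be a matrix over $\FF_q\subseteq E$ with kernel $C_0\subseteq\FF_q^m$, and let $c\in E^m$. If $c\neq0$ and $Hc=0$, then $\wt(c)\ge d(C_0)$. If $Hc=Hw$ with $w\in\FF_q^m$, then $w+C_0$ contains a word with support inside $\supp(c)$.
\end{fact}

\begin{fact}\label{weil}
A projective plane curve of degree $h$ that is irreducible over $\FF_Q$ has at most $Q+h^2\sqrt Q$ points over $\FF_Q$.
\end{fact}

Indeed, for an absolutely irreducible curve the bound $Q+1+(h-1)(h-2)\sqrt Q$ is proved in \cite{AP}. Otherwise every rational point lies on two distinct conjugate components, and B\'ezout's theorem gives at most $h^2$ points.

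\begin{fact}[Gauss sums]\label{gauss}
If $U$ is a subgroup of $E^*$ and $\psi$ is a nontrivial additive character of the finite field $E$, then $|\sum_{u\in U}\psi(u)|\le|E|^{1/2}$.
\end{fact}

\section{Cyclic codes on the projective plane}\label{plane}

\subsection{The model by Singer}

Let $Q$ be a power of $q$, and put
\[
K=\FF_{Q^3},\qquad E=\FF_{Q^{12}},\qquad N=Q^2+Q+1 .
\]
Let $G\subseteq K^*$ be the group of $N$-th roots of unity. Note that $N$ is odd and is prime to both $p$ and $Q+1$.

Since $K$ is a three-dimensional space over $\FF_Q$, the points of the projective plane over $\FF_Q$ are the classes $z\FF_Q^*$ with $z\in K^*$. The homomorphism $z\mapsto z^{1-Q^2}$ has kernel $\FF_Q^*$ and image $G$. As in \cite{Singer}, we use it to identify the plane with $G$. For $x\in G$ we always write $y=-x^{Q+1}$. If $z$ represents the point $x$, then
\begin{equation}\label{coords}
x=z/z^{Q^2},\qquad y=-z^Q/z^{Q^2}.
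\end{equation}
Every line has an equation $\Tr_{K/\FF_Q}(z_0z)=0$. Dividing by $(z_0z)^{Q^2}$, we see that the lines are the sets
\[
\ell_g=\{x\in G:\ 1+gx+(gx)^{Q+1}=0\}=\{x\in G:\ y=g^{-(Q+1)}(1+gx)\},\qquad g\in G .
\]
Each line has $Q+1$ points and comes from exactly one $g$.

Until Subsection~\ref{descent}, a word is a function $f:G\to E$. For integers $k$ and $b\ge0$ we put
\[
S_f(k,b)=\sum_{x\in G}f(x)\,x^{-k}y^b,\qquad \nu(k,b)=k-(Q+1)b .
\]
Since $x^{-k}y^b=\pm x^{-\nu(k,b)}$, any family of equations $S_f(k,b)=0$ defines a cyclic code of length $N$ over $E$.

\subsection{Weighted lines}

For a power series $V\in E[[X]]$, let $\langle V\rangle_{k,b}$ be the coefficient of $X^k$ in $(1+X)^bV$. It is zero when $k<0$.

\begin{definition}
Let $g\in G$ and $V\in E[X]$. The \textbf{weighted line} $[V]_g$ is the word equal to $(1+gx)V(gx)$ for $x\in\ell_g$ and to zero elsewhere.
\end{definition}

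\begin{lemma}\label{line}
Let $f=[V]_g$ with $\deg V\le D$. If $k\le Q$, $b\ge0$ and $b-k\le Q-2-D$, then
\[
S_f(k,b)=g^{\nu(k,b)}\langle V\rangle_{k,b}.
\]
\end{lemma}

\begin{proof}
The points of $\ell_1$ are the $Q+1$ roots of $X^{Q+1}+X+1$, and their inverses are the roots of $X^{Q+1}+X^Q+1$. Let $\pi_a=\sum_{x\in\ell_1}x^a$. Newton's identities give $\pi_a=0$ for $1\le a\le Q-1$ and $\pi_{-a}=(-1)^a$ for $0\le a\le Q$. Thus, for $-Q\le a\le Q-2$, the sum $\sum_{x\in\ell_1}(1+x)x^a=\pi_a+\pi_{a+1}$ is $1$ if $a=0$ and is $0$ otherwise.

On $\ell_g$ we have $x^{-k}y^b=g^{\nu(k,b)}(gx)^{-k}(1+gx)^b$, and $gx$ runs over $\ell_1$. Hence
\[
S_f(k,b)=g^{\nu(k,b)}\sum_{x\in\ell_1}(1+x)\cdot x^{-k}(1+x)^bV(x).
\]
All exponents in the Laurent polynomial $X^{-k}(1+X)^bV(X)$ lie between $-Q$ and $Q-2$. So the sum equals its constant term, which is $\langle V\rangle_{k,b}$.
\end{proof}

\begin{definition}
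We denote by $\mathcal R_D$ the cyclic code defined by $S_f(k,b)=0$ for all $(k,b)$ in
\[
\mathcal Z_0=\{(k,b):\ k\le-1,\ b\ge0,\ b-k\le Q-2-D\}.
\]
\end{definition}

Equivalently, $f\in\mathcal R_D$ if and only if
\begin{equation}\label{orth}
\sum_{x\in G}x\,f(x)\,F(x,y)=0\quad\text{for all }F\in E[X,Y]\text{ with }\deg F\le\Delta,\qquad \Delta:=Q-3-D .
\end{equation}
Up to a scaling of coordinates and an extension of scalars, $\mathcal R_D$ is the dual of a projective Reed--Muller code. The cyclic structure of such codes is classical \cite{DGM}. By Lemma~\ref{line}, $\mathcal R_D$ contains all weighted lines with $\deg V\le D$.

\subsection{Rationale for our construction}

We want to represent the $i$-th coordinate of a given code $C_0=\ker H$ by a weighted line on $\ell_{g_i}$, so that a word of weight $t$ becomes a word of weight about $tQ$. The obstacle is that we may only prescribe the vanishing of single sums $S_f(k,b)$, never of linear combinations of them.

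By Lemma~\ref{line}, however, one such sum already is a linear combination of the coefficients of $V$. We use these coefficients as auxiliary variables, and we impose three families of zeros.
\begin{itemize}
\item[-] The first family is $\mathcal Z_0$. It forces a word of small weight to lie on few lines.
\item[-] The second family consists of arithmetic progressions of zeros. A progression imposes one relation $\langle V\rangle_{k,b}=0$ on every line separately. Together these relations make $V$ evaluate a prescribed matrix.
\item[-] The third family adds up the results over all lines, and so applies the rows of $H$.
\end{itemize}
The relations in the second family have coefficients in $\FF_p$. For this reason the resulting code contains the Galois conjugates of our copy of $C_0$, besides its cyclic shifts. We will show that all these copies satisfy the parity checks separately, so they cannot combine into a lighter word.

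\section{Results on weighted lines}\label{results}

We first show what can be achieved with relations of the form $\langle V\rangle_{k,b}=0$.

\begin{lemma}\label{circuit}
Let $B>1$ be a power of $p$, let $1\le s\le B$, and let $(A_{\tau\iota})$, $0\le\tau<B$, $0\le\iota<s$, be a matrix over $\FF_p$. Put $k_\tau=B^2+\tau B+B-1$. There are an explicit set $\mathcal P$ of pairs $(k,b)$ with $0\le k<3B^2$ and $0\le b<B^3$, and an explicit injective linear map $v\mapsto V_v$ from $E^s$ to the polynomials of degree less than $2B^2$, such that:
\begin{enumerate}
\item a series $V$ satisfies $\langle V\rangle_{k,b}=0$ for all $(k,b)\in\mathcal P$ if and only if $V\equiv V_v \pmod{X^{3B^2}}$ for some $v\in E^s$;
\item $\langle V_v\rangle_{k_\tau,B-1}=\sum_\iota A_{\tau\iota}v_\iota$ for $0\le\tau<B$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $0\le\tau,\iota<B$, let $\beta_{\tau\iota}\in\{0,\dots,p-1\}$ represent $(-1)^{\tau+\iota+1}A_{\tau\iota}$ if $\iota<s$, and let $\beta_{\tau\iota}=0$ otherwise. Write $V=\sum_kc_kX^k$. The set $\mathcal P$ contains one pair $(k,b)$ for each $k$ with $s\le k<3B^2$, according to the following table.
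\[
\begin{array}{lll}
\text{range of }k & b & \text{relation }\langle V\rangle_{k,b}=0\\ \hline
s\le k<B & 0 & c_k=0\\
B\le k<B^2 & B & c_k+c_{k-B}=0\\
k=B^2+\tau B+\iota\quad(0\le\tau,\iota<B)\qquad & \beta_{\tau\iota}B^2\qquad & c_k+\beta_{\tau\iota}\,c_{k-B^2}=0\\
2B^2\le k<3B^2 & 0 & c_k=0
\end{array}
\]
The last column follows from $(1+X)^B=1+X^B$ and $(1+X)^{\beta B^2}\equiv1+\beta X^{B^2}\pmod{X^{2B^2}}$. The system is triangular, with free unknowns $v_\iota=c_\iota$ for $\iota<s$. Modulo $X^{3B^2}$ its solutions are
\[
V_v=\sum_{\tau<B}\ \sum_{\iota<s}(-1)^\tau v_\iota\,X^{\tau B+\iota}\bigl(1-\beta_{\tau\iota}X^{B^2}\bigr).
\]
This proves 1. In characteristic $p$ we have $(1+X)^{B-1}=\sum_{j<B}(-X)^j$ and $(-1)^{B-1}=1$. Therefore
\[
\langle V_v\rangle_{k_\tau,B-1}=\sum_{\iota<B}(-1)^{\iota}c_{B^2+\tau B+\iota}=\sum_{\iota<s}(-1)^{\tau+\iota+1}\beta_{\tau\iota}v_\iota=\sum_{\iota<s}A_{\tau\iota}v_\iota .\qedhere
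\]
\end{proof}

\begin{example}
Let $p=B=s=2$. Then
\[
V_v=(v_0+v_1X)(1+X^2)+X^4\bigl(A_{00}v_0+A_{01}v_1X+A_{10}v_0X^2+A_{11}v_1X^3\bigr).
\]
The first term holds one copy of $v$ for each row of $A$, and the second multiplies the copies by the entries of $A$. The coefficients of $X^5$ and $X^7$ in $(1+X)V_v$ are the two entries of $Av$.
\end{example}

The next proposition is a converse to Lemma~\ref{line}. It is proved in Section~\ref{proof}.

\begin{proposition}\label{structure}
Let $m\ge1$, $D\ge20m$ and $Q\ge256D^4$. Let $f\in\mathcal R_D$ with $\wt(f)\le mQ$. Then there are a set $\Lambda\subseteq G$ with $|\Lambda|\le m$ and series $V_g\in E[[X]]$, $g\in\Lambda$, such that:
\begin{enumerate}
\item the lines $\ell_g$, $g\in\Lambda$, cover $\supp(f)$, and each of them contains at least $Q-D-m$ points of $\supp(f)$ that lie on none of the others;
\item $V_g\not\equiv0\pmod{X^{D+m+2}}$ for every $g\in\Lambda$;
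\item for $k\ge0$ and $0\le b\le Q-2-D$,
\[
S_f(k,b)=\sum_{g\in\Lambda}g^{\nu(k,b)}\langle V_g\rangle_{k,b}.
\]
\end{enumerate}
\end{proposition}

Statements like 1.\ have a long history. Small weight words of the code spanned by the lines of the plane are combinations of few lines \cite{SW}, and small weight words of dual algebraic-geometric codes lie on curves of low degree \cite{Couvreur,FM}. Our proof of 1.\ starts with an interpolation step in the manner of Welch--Berlekamp and Sudan \cite{Sudan}. Moments of low degree and the recurrences they satisfy are also the basis of the recent hardness proofs \cite{OpenAI,Song}.

\section{Proof of Proposition \ref{structure}}\label{proof}

\subsection{Preliminaries of proof}

If $f=0$ we take $\Lambda=\emptyset$, so we assume $f\neq0$. We fix a basis of $K$ over $\FF_Q$, and so homogeneous coordinates $(u:v:w)$ over $\FF_Q$ on the plane. We represent each point $x$ by an element $z_x\in K$, with last coordinate $1$ whenever this coordinate is nonzero.

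By Fact~\ref{moore}, the three coordinates of $z$ are $K$-linear combinations of $z,z^Q,z^{Q^2}$. So, by \eqref{coords}, a form of degree $\Delta$ in the coordinates, divided by $z^{\Delta Q^2}$, is a polynomial of degree at most $\Delta$ in $x,y$. Put $\varphi(x)=xf(x)/z_x^{\Delta Q^2}$. Then $\varphi$ has the same support as $f$, and \eqref{orth} gives
\begin{equation}\label{forms}
\sum_{x\in G}\varphi(x)F(z_x)=0\quad\text{for every form $F$ of degree $\Delta$ over $E$.}
\end{equation}

\subsection{Sketch of proof}

\begin{itemize}
\item \textbf{Step I.} The support of $f$ lies on a curve of degree at most $2D$.
\item \textbf{Step II.} A curve of least degree through the support is a union of lines.
\item \textbf{Step III.} The equation of this union gives a linear recurrence for the generating series of the sums $S_f(k,b)$. Solving it produces the $V_g$.
\end{itemize}

\subsection{First part of the proof}

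Consider the restriction of $\varphi$ to the affine plane $w=1$, as a function of $(u,v)\in\FF_Q^2$. Applying \eqref{forms} to multiples of $w$, we see that it is orthogonal to all polynomials in $u,v$ of degree at most $\Delta-1$.

Let $F\in E[u,v]$ have degree at most $D$, and put
\[
\psi=F\varphi,\qquad M_j(u)=\sum_{v\in\FF_Q}\psi(u,v)v^j\qquad(0\le j\le Q/3).
\]
The function $M_j$ is orthogonal to $u^a$ for $a\le\Delta-1-D-j=Q-4-2D-j$. By Fact~\ref{dualRS}, it is a polynomial of degree at most $2D+j+2$. So the conditions $M_0=\dots=M_{2m-1}=0$ amount to at most
\[
2m(2D+2m+2)<D^2/2
\]
homogeneous linear equations in the $\binom{D+2}{2}$ coefficients of $F$. We choose a solution $F\ne0$.

Call $\psi(u,\cdot)$ a \emph{row}. By Fact~\ref{vdm}, a nonzero row has more than $2m$ nonzero entries. As $\wt(\psi)\le mQ$, fewer than $Q/2$ rows are nonzero. Thus every $M_j$ has more than $Q/2$ roots. Its degree is at most $2D+Q/3+2\le Q/2$, so $M_j=0$ for all $j\le Q/3$. By Fact~\ref{vdm} again, a nonzero row has more than $Q/3$ nonzero entries, and so fewer than $3m$ rows are nonzero.

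Hence $\supp(f)$ is covered by the curve $F=0$, fewer than $3m$ lines $u=\text{const}$, and the line $w=0$. So a nonzero form over $E$ of degree at most $D+3m\le2D$ vanishes on $\supp(f)$. We expand its coefficients in a basis of $E$ over $\FF_Q$. Since the points are rational, every component vanishes on $\supp(f)$, and we obtain such a form over $\FF_Q$.

\subsection{Second part of the proof}

Let $\Gamma$ be a nonzero form over $\FF_Q$ of least degree that vanishes on $\supp(f)$. It is squarefree and $\deg\Gamma\le2D$. Suppose that it has a factor $\Gamma_1$ of degree $h\ge2$ that is irreducible over $\FF_Q$.

Let $\Omega$ be the set of points of $\supp(f)$ where $\Gamma/\Gamma_1$ does not vanish. By minimality $\Omega$ contains a point $x_0$. The set $\Omega$ lies on the curve $\Gamma_1=0$, so Fact~\ref{weil} gives $|\Omega|\le Q+4D^2\sqrt Q\le 5Q/4$.

We cover $\Omega\setminus\{x_0\}$ by lines that miss $x_0$. As long as there are two uncovered points that are not collinear with $x_0$, we take the line joining them. When this stops, the uncovered points lie on one line through $x_0$. This line is not a component of $\Gamma_1$, so there are at most $h$ such points, and we use one more line for each. In all we use at most $5Q/8+2D\le\Delta-2D$ lines.

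Multiply $\Gamma/\Gamma_1$ by the equations of these lines and by a suitable power of a linear form that is nonzero at $x_0$. The result is a form of degree $\Delta$ that vanishes at every point of $\supp(f)$ except $x_0$. This contradicts \eqref{forms}.

So $\Gamma$ defines a union of $r\le2D$ distinct lines $\ell_g$, $g\in\Lambda$. By minimality, none of them can be omitted from this cover of $\supp(f)$.

\subsection{Third part of the proof}

For $g\in\Lambda$ we define in $E[X,Y]$
\[
Y_g=g^{-(Q+1)}(1+gX),\qquad \Pi=\prod_{g\in\Lambda}(Y-Y_g),\qquad \Pi_g=\Pi/(Y-Y_g).
\]
For $F\in E[X,Y]$ we write $Ff$ for the word $x\mapsto F(x,y)f(x)$. Then $\Pi f=0$. The word $f_g=\Pi_gf$ is nonzero, and its support consists of the points of $\supp(f)$ that lie on $\ell_g$ and on no other line of the cover. By \eqref{orth},
\begin{equation}\label{fg}
\sum_{x\in G}f_g(x)x^a=0\qquad\text{for }1\le a\le\Delta+2-r .
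\end{equation}
Fact~\ref{vdm} gives $\wt(f_g)\ge\Delta+3-r=Q-D-r$. Thus $r(Q-3D)\le mQ$. Since $Q>3D(m+1)$, it follows that $r\le m$. This proves 1.

Let $\Theta:E[[X]][Y]\to E[[X]]$ be the $E[[X]]$-linear map given by
\[
\Theta(Y^b)=\sum_{k\ge0}S_f(k,b)X^k .
\]
We claim that
\begin{equation}\label{theta}
\Theta(F)=\sum_{k\ge0}S_{Ff}(k,0)X^k\qquad\text{for }F\in E[X,Y],\ \deg F\le\Delta+1 .
\end{equation}
Indeed, for $F=X^aY^b$ the right side is $\sum_{k\ge0}S_f(k-a,b)X^k$. The terms with $k<a$ vanish because $(k-a,b)\in\mathcal Z_0$, and the others add up to $X^a\Theta(Y^b)$. In particular $\Theta(Y^j\Pi)=0$ whenever $j+r\le\Delta+1$.

The constant terms $g^{-(Q+1)}$ of the $Y_g$ are distinct, so $\Pi_g(X,Y_g)$ is a unit of $E[[X]]$. By Lagrange interpolation over $E[[X]]$,
\[
Y^b-\sum_{g\in\Lambda}Y_g^b\,\frac{\Pi_g}{\Pi_g(X,Y_g)}
\]
is a multiple of $\Pi$, and the cofactor is zero or has degree at most $b-r$ in $Y$. Define $V_g$ by $V_g(gX)=\Theta(\Pi_g)/\Pi_g(X,Y_g)$. Applying $\Theta$, we get for $b\le\Delta+1=Q-2-D$
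\[
\Theta(Y^b)=\sum_{g\in\Lambda}g^{-(Q+1)b}(1+gX)^b\,V_g(gX).
\]
Comparing the coefficients of $X^k$ gives 3.

Finally, \eqref{theta} shows that the coefficient of $X^k$ in $\Theta(\Pi_g)$ is $\sum_xf_g(x)x^{-k}$. Suppose that it vanishes for $0\le k\le D+r+1$. Together with \eqref{fg}, this makes $f_g$ orthogonal to $(D+r+2)+(\Delta+2-r)=Q+1$ consecutive powers of $x$. As $0<\wt(f_g)\le Q+1$, this contradicts Fact~\ref{vdm}. Hence $\Theta(\Pi_g)$, and so $V_g$, has order at most $D+m+1$. This proves 2.\ and completes the proof of Proposition~\ref{structure}. \qed

\section{Embedding a linear code in a cyclic code}\label{embedding}

We can now prove our main result. By deleting dependent rows and adding zero rows, we may take any parity-check matrix to be square.

\begin{theorem}\label{main}
There is a deterministic algorithm that receives an $m\times m$ matrix $H$ over $\FF_q$, with kernel $C_0\neq0$, and a number $0<\eps\le1/2$ with $1/\eps$ an integer. In time polynomial in $m$ and $1/\eps$, it returns a cyclic code $C\subseteq\FF_q^n$ of primitive length, a positive integer $W$, and an $\FF_q$-linear map $\Phi:\FF_q^m\to\FF_q^n$ with $\Phi(C_0)\subseteq C$, such that the following hold.
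\begin{enumerate}
\item For every $w\in\FF_q^m$,
\[
(1-\eps)W\wt(w)\le\wt(\Phi(w))\le(1+\eps)W\wt(w).
\]
\item The minimum distances satisfy
\[
(1-\eps)W\,d(C_0)\le d(C)\le(1+\eps)W\,d(C_0).
\]
\item From $w$ and any $c\in\Phi(w)+C$ one can compute in polynomial time a word $w'\in w+C_0$ with $(1-\eps)W\wt(w')\le\wt(c)$. Hence
\[
(1-\eps)W\dist(w,C_0)\le\dist(\Phi(w),C)\le(1+\eps)W\dist(w,C_0).
\]
\item For each $i$ there is a location $\omega_i$ such that $\Phi(w)(\omega_i)$ is a fixed nonzero multiple of $w_i$. Each syndrome of $\Phi(w)$ is a fixed multiple, possibly zero, of a fixed entry of $Hw$.
\end{enumerate}
\end{theorem}

We first build a cyclic code over $E$ and then pass to $\FF_q$.

\subsection{The outer code}

For $Q=q^M$ put
\[
\mu=[K:\FF_p],\qquad s=m\mu,\qquad J=m^2\mu+1 .
\]
Let $B$ be the least power of $p$ with $B\ge m\mu J$, and let $D=2B^2$. We take the least $M\ge1$ such that
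\begin{equation}\label{sizeQ}
Q\ge256D^4\qquad\text{and}\qquad Q\ge2D/\eps .
\end{equation}
Since $D=O(m^6\log^4Q)$, this $Q$ is polynomial in $m$ and $1/\eps$. So all the fields involved have polynomial size and can be listed. Note that $B\ge12m$, so that $D\ge20m$ and $D+m+2\le3B^2$.

We choose a basis $\gamma_1,\dots,\gamma_\mu$ of $K$ over $\FF_p$ and distinct elements $g_1,\dots,g_m\in G$. We identify the indices $\iota<s$ with the pairs $(i,e')$, where $1\le i\le m$ and $1\le e'\le\mu$. We write each $\tau$ with $0\le\tau<m\mu J$ uniquely as
\begin{equation}\label{tau}
\tau=(\rho-1)\mu J+(e-1)J+j,\qquad 1\le\rho\le m,\quad1\le e\le\mu,\quad0\le j<J .
\end{equation}
With $k_\tau$ as in Lemma~\ref{circuit}, put $\nu_\tau=\nu(k_\tau,B-1)$, so that $\nu_\tau=\nu_0+\tau B$. We define the entries $A_{\tau,(i,e')}\in\FF_p$ by
\begin{equation}\label{defA}
\sum_{e'=1}^\mu A_{\tau,(i,e')}\,\gamma_{e'}=\gamma_e\,H_{\rho i}\;g_i^{-\nu_\tau},
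\end{equation}
and we let the rows of $A$ with $\tau\ge m\mu J$ be zero. Let $\mathcal P$ and $V_v$ be given by Lemma~\ref{circuit} for this matrix.

\begin{definition}
The \textbf{outer code} $\Cout$ is the cyclic code of length $N$ over $E$ defined by $S_f(k,b)=0$ for all $(k,b)\in\mathcal Z_0\cup\mathcal Z_1\cup\mathcal Z_2$, where
\[
\mathcal Z_1=\{(k,b+jB^3):\ (k,b)\in\mathcal P,\ 0\le j<m\},\qquad
\mathcal Z_2=\{(k_\tau,B-1):\ 0\le\tau<m\mu J\}.
\]
\end{definition}

The pairs in $\mathcal Z_1\cup\mathcal Z_2$ satisfy $0\le k<3B^2$ and $0\le b\le B^4$. By \eqref{sizeQ}, Lemma~\ref{line} and Proposition~\ref{structure} apply to them. Since $(1+X)^{B^3}=1+X^{B^3}$ and $B^3\ge3B^2$, every series $V$ satisfies
\begin{equation}\label{period}
\langle V\rangle_{k,b+jB^3}=\langle V\rangle_{k,b}\qquad\text{for }k<3B^2 .
\end{equation}

Let $v^{(i)}\in E^s$ have the entry $\gamma_{e'}$ at $(i,e')$ for each $e'$, and zero entries elsewhere. For $w\in\FF_q^m$ we put
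\[
a_i=[V_{v^{(i)}}]_{g_i},\qquad \Phi_0(w)=\sum_{i=1}^mw_i\,a_i .
\]

\begin{lemma}\label{complete}
Let $w\in\FF_q^m$ and $f=\Phi_0(w)$. Then $S_f$ vanishes on $\mathcal Z_0\cup\mathcal Z_1$, and with the notation \eqref{tau}
\begin{equation}\label{synd}
S_f(k_\tau,B-1)=\gamma_e\,(Hw)_\rho .
\end{equation}
In particular $\Phi_0(C_0)\subseteq\Cout$. Moreover, for each $i$ there are at least $Q-D-m$ points where $a_i$ is nonzero and all other $a_{i'}$ are zero. Hence
\[
(Q-D-m)\wt(w)\le\wt(f)\le(Q+1)\wt(w).
\]
\end{lemma}

\begin{proof}
By Lemma~\ref{line}, $S_{a_i}$ vanishes on $\mathcal Z_0$. By \eqref{period} and Lemma~\ref{circuit}, it also vanishes on $\mathcal Z_1$. By Lemma~\ref{circuit} and \eqref{defA},
\[
S_{a_i}(k_\tau,B-1)=g_i^{\nu_\tau}\sum_{e'}A_{\tau,(i,e')}\gamma_{e'}=\gamma_eH_{\rho i},
\]
and \eqref{synd} follows by linearity. The nonzero polynomial $(1+X)V_{v^{(i)}}$ has degree at most $D$. So $a_i$ vanishes at no more than $D$ of the $Q+1$ points of $\ell_{g_i}$. At most $m-1$ of these points lie on the other lines.
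\end{proof}

\subsection{Words of small weight}

\begin{lemma}\label{sound}
Let $w\in\FF_q^m$ and $f\in\Phi_0(w)+\Cout$.
\begin{enumerate}
\item From $w$ and $f$ one can compute in polynomial time a word $w'\in w+C_0$ such that $(Q-D-m)\wt(w')\le\wt(f)$.
\item If $w=0$ and $f\ne0$, then $\wt(f)\ge(Q-D-m)\,d(C_0)$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $\wt(f)>mQ$, both claims hold trivially, with $w'=w$. So we assume $\wt(f)\le mQ$. The word $f$ has the same sums as $\Phi_0(w)$ on $\mathcal Z_0\cup\mathcal Z_1\cup\mathcal Z_2$, and in particular $f\in\mathcal R_D$. Let $\Lambda$ and $V_g$ be as in Proposition~\ref{structure}. Then
\begin{equation}\label{count}
|\Lambda|\le m,\qquad \wt(f)\ge(Q-D-m)\,|\Lambda| .
\end{equation}

\emph{The zeros in $\mathcal Z_1$.} Let $(k,b)\in\mathcal P$. By Proposition~\ref{structure} and \eqref{period},
\[
\sum_{g\in\Lambda}g^{\nu(k,b)}\langle V_g\rangle_{k,b}\,\bigl(g^{-(Q+1)B^3}\bigr)^j=0\qquad(0\le j<m).
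\]
The elements $g^{-(Q+1)B^3}$ are distinct, because $(Q+1)B^3$ is prime to $N$. So Fact~\ref{vdm} gives $\langle V_g\rangle_{k,b}=0$ for each $g\in\Lambda$. By Lemma~\ref{circuit}, $V_g\equiv V_{v(g)}\pmod{X^{3B^2}}$ for some $v(g)\in E^s$. Since $D+m+2\le3B^2$, part 2.\ of Proposition~\ref{structure} shows that $v(g)\neq0$. For $g\notin\Lambda$ we put $v(g)=0$.

\emph{A change of basis.} Let $\sigma$ run over the Galois group of $K$ over $\FF_p$. By Fact~\ref{moore} there are unique $c_{i,\sigma}(g)\in E$ such that
\[
v(g)_{(i,e')}=\sum_\sigma c_{i,\sigma}(g)\,\sigma(\gamma_{e'})\qquad\text{for all }e' .
\]
For a given $g$, some $c_{i,\sigma}(g)$ is nonzero exactly when $g\in\Lambda$. For each $\sigma$ and each $u\in G$ we define the vector
\[
c^{\sigma,u}=\bigl(c_{i,\sigma}(u\,\sigma(g_i))\bigr)_{1\le i\le m}\in E^m .
\]
The $m$ elements $u\,\sigma(g_i)$ are distinct, so $\wt(c^{\sigma,u})\le|\Lambda|$. At most $m\mu|\Lambda|\le J-1$ of these vectors are nonzero, and at least one is nonzero if $f\ne0$.

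\emph{The sums on $\mathcal Z_2$.} The entries of $A$ are fixed by every $\sigma$. Using \eqref{synd}, Proposition~\ref{structure}, Lemma~\ref{circuit}, and the image of \eqref{defA} under $\sigma$, we get
\begin{align*}
\gamma_e(Hw)_\rho&=\sum_{g\in G}g^{\nu_\tau}\sum_{i,e'}A_{\tau,(i,e')}\,v(g)_{(i,e')}\\
&=\sum_{g\in G}\ \sum_{i,\sigma}c_{i,\sigma}(g)\,\sigma(\gamma_e)\,\sigma(H_{\rho i})\,\bigl(g/\sigma(g_i)\bigr)^{\nu_\tau}\\
&=\sum_{u\in G}u^{\nu_\tau}\sum_\sigma\sigma(\gamma_e)\,\bigl(\sigma(H)\,c^{\sigma,u}\bigr)_\rho .
\end{align*}
Put $b^{\sigma,u}=\sigma(H)c^{\sigma,u}$ for $(\sigma,u)\neq(\id,1)$, and $b^{\id,1}=Hc^{\id,1}-Hw$. At most $J$ of these vectors are nonzero, and the identity above reads
\[
\sum_{u\in G}u^{\nu_0+\tau B}\sum_\sigma\sigma(\gamma_e)\,b^{\sigma,u}_\rho=0 .
\]
For fixed $\rho$ and $e$, it holds for $J$ consecutive values of $\tau$. The map $u\mapsto u^B$ is injective on $G$, so by Fact~\ref{vdm} the inner sum vanishes for every $u$. This is true for every $e$, so Fact~\ref{moore} gives $b^{\sigma,u}=0$ for all $\sigma$ and $u$.

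\emph{Conclusion.} We have $Hc^{\id,1}=Hw$, and $c^{\id,1}$ is supported in $I=\{i:\ g_i\in\Lambda\}$. By Fact~\ref{scalars}, some $w'\in w+C_0$ is supported in $I$. The set $I$ is easy to compute: $\ell_g$ contains more than $m$ points of $\supp(f)$ if $g\in\Lambda$, and at most $m$ otherwise. So $w'$ is found by Gaussian elimination, and 1.\ follows from \eqref{count}.

If $w=0$ and $f\ne0$, some nonzero $c^{\sigma,u}$ lies in the kernel of $\sigma(H)$. The kernel of $\sigma(H)$ in $\FF_q^m$ is $\sigma(C_0)$, which has minimum distance $d(C_0)$. By Fact~\ref{scalars}, $|\Lambda|\ge\wt(c^{\sigma,u})\ge d(C_0)$, and 2.\ follows from \eqref{count}.
\end{proof}

\subsection{Proof of Theorem \ref{main}}\label{descent}

We concatenate $\Cout$ with an irreducible cyclic code of coprime length, a device due to Berlekamp and Justesen \cite{BJ}. Put
\[
N'=Q^9+Q^6+Q^3+1,\qquad n=Q^{12}-1=(Q-1)NN',\qquad W=(1-1/q)(Q-1)N'Q .
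\]
Since $N'\equiv4\pmod N$ and $N$ is odd, $N$ and $N'$ are coprime. Let $U\subseteq E^*$ be the subgroup of order $N'$. Then $\omega\mapsto(\omega^{(Q-1)N'},\omega^{(Q-1)N})$ is a homomorphism of $E^*$ onto $G\times U$, with kernel of order $Q-1$. For $f:G\to E$ we define $\tilde f:E^*\to\FF_q$ by
\[
\tilde f(\omega)=\Tr_{E/\FF_q}\bigl(\omega^{(Q-1)N}f(\omega^{(Q-1)N'})\bigr),
\]
and we put
\[
C=\{\tilde f:\ f\in\Cout\},\qquad \Phi(w)=\widetilde{\Phi_0(w)} .
\]
The map $f\mapsto\tilde f$ is $\FF_q$-linear. The code $\Cout$ is cyclic and $E$-linear, so $C$ is invariant under multiplication of $\omega$ by any element of $E^*$. Thus $C$ is cyclic of primitive length $n$, and $\Phi(C_0)\subseteq C$. All these objects have polynomial size and are computed by linear algebra.

\emph{Weights.} Let $\lambda\in E^*$ and let $\psi$ be the canonical additive character of $E$. The number of $u\in U$ with $\Tr_{E/\FF_q}(\lambda u)\neq0$ is
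\[
N'-\frac1q\sum_{a\in\FF_q}\sum_{u\in U}\psi(a\lambda u).
\]
By Fact~\ref{gauss}, it differs from $(1-1/q)N'$ by at most $(1-1/q)Q^6$. As $N'\ge Q^9$, every word $f$ satisfies
\begin{equation}\label{concat}
(1-Q^{-3})\,\frac WQ\,\wt(f)\le\wt(\tilde f)\le(1+Q^{-3})\,\frac WQ\,\wt(f).
\end{equation}
In particular $f\mapsto\tilde f$ is injective, and $f$ is recovered from $\tilde f$ by linear algebra. By \eqref{sizeQ},
\[
(1+Q^{-3})\,\frac{Q+1}Q\le1+\eps,\qquad(1-Q^{-3})\,\frac{Q-D-m}Q\ge1-\frac{2D}Q\ge1-\eps .
\]
So \eqref{concat} and Lemma~\ref{complete} give part 1.\ of the theorem, and with it the upper bounds in 2.\ and 3. The lower bounds and the algorithm in 3.\ follow from \eqref{concat} and Lemma~\ref{sound}.

\emph{Locations.} Take a point $x_i\in G$ where $a_i$ is nonzero and all other $a_{i'}$ are zero. Take $u_i\in U$ with $\Tr_{E/\FF_q}(u_ia_i(x_i))\ne0$, and let $\omega_i$ be a preimage of $(x_i,u_i)$. Then $\Phi(w)(\omega_i)=w_i\Tr_{E/\FF_q}(u_ia_i(x_i))$.

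\emph{Syndromes.} Write $f(x)=\sum_{\kappa=0}^{N-1}f_\kappa x^\kappa$, where $f_\kappa=\sum_xf(x)x^{-\kappa}$ because $N\equiv1\pmod p$. Then
\begin{equation}\label{expand}
\tilde f(\omega)=\sum_{l=0}^{12M-1}\ \sum_{\kappa=0}^{N-1}f_\kappa^{\,q^l}\;\omega^{q^l(Q-1)(N+\kappa N')} .
\end{equation}
The order of $q$ modulo $N'$ is $12M$, since it divides $12M$ and $N'>q^{6M}$. So the residue of $q^l(N+\kappa N')$ modulo $N'$ is nonzero and determines $l$, and then its residue modulo $N$ determines $\kappa$. Hence the exponents in \eqref{expand} are nonzero and distinct modulo $n$. It follows that, for each $a$, either $s_a(\tilde f)=0$ for all $f$, or $s_a(\tilde f)=-f_\kappa^{\,q^l}$ for all $f$, with $l$ and $\kappa$ depending only on $a$.

Suppose that we are in the second case and that $a$ lies in the complete defining set of $C$. Then $f_\kappa$ vanishes on $\Cout$, so the word $x\mapsto x^\kappa$ is not in $\Cout$. This means that $\kappa\equiv\nu(k,b)\pmod N$ for some $(k,b)\in\mathcal Z_0\cup\mathcal Z_1\cup\mathcal Z_2$, and then $f_\kappa=\pm S_f(k,b)$. For $f=\Phi_0(w)$, Lemma~\ref{complete} shows that this is either always $0$ or always $\pm\gamma_e(Hw)_\rho$, with $e$ and $\rho$ fixed. Since $(Hw)_\rho\in\FF_q$, its $q^l$-th power is again a fixed multiple of $(Hw)_\rho$. This proves 4. \qed

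\section{Decoding and general error locator polynomials}\label{decoding}

\subsection{Bounded distance decoding}

\begin{theorem}\label{bdd}
Fix $\FF_q$ and a rational number $0<\theta\le1/2$. Then $\BDD_\theta$ for linear codes reduces to $\BDD_\theta$ for cyclic codes of primitive length, by a deterministic promise-preserving polynomial-time reduction. The same holds for the search versions.

Hence $\BDD_\theta$ is NP-hard for cyclic codes under randomized reductions. Unless $\mathrm{NP}=\mathrm{RP}$, no polynomial-time algorithm corrects fewer than $\theta\,d(C)$ errors in every cyclic code $C$ over $\FF_q$.
\end{theorem}

\begin{proof}
Let $(H,s,t)$ be an instance, with code $C_0$ of length $m$. We may assume that $C_0\ne0$ and that $s=Hw$ for a known $w$, since otherwise linear algebra solves the instance. Let $b$ be the denominator of $\theta$. We apply Theorem~\ref{main} with $\eps=1/(2bm)$, and we output the code $C$, the syndrome of $\Phi(w)$, and the radius $t'=\lfloor(1+\eps)Wt\rfloor$.

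The promise gives $\theta d(C_0)-t\ge1/b$, while $\eps(t+\theta d(C_0))\le\eps m<1/b$. Therefore
\[
t'\le(1+\eps)Wt<\theta(1-\eps)W\,d(C_0)\le\theta\,d(C),
\]
and the new instance satisfies the promise. If $\dist(w,C_0)\le t$, then $\dist(\Phi(w),C)\le t'$. Conversely, let $c\in\Phi(w)+C$ have weight at most $t'$. Part 3.\ of Theorem~\ref{main} yields $w'\in w+C_0$ with $(1-\eps)\wt(w')\le(1+\eps)t$. As $\eps(2t+1)<1$, this forces $\wt(w')\le t$. This proves both reductions.

Hardness now follows from Theorem~\ref{thmKL}. A polynomial-time decoder would solve the decision problem, since we can run it within its time bound and check its output.
\end{proof}

\begin{corollary}\label{approx}
For every fixed $\FF_q$ there is $c>0$ such that, for cyclic codes of primitive length $n$, both the minimum distance and the distance of a given word from the code are NP-hard to approximate within a factor $n^c$, under deterministic reductions.
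\end{corollary}

\begin{proof}
We apply Theorem~\ref{main} with $\eps=1/3$ to the instances of Theorem~\ref{thmgap}. Instances with the zero code or with bounded length are solved directly. The gap $m^{1/2}$ becomes $m^{1/2}/2$, and $n$ is polynomial in $m$.
\end{proof}

\subsection{The size of locators}

By part 4.\ of Theorem~\ref{main}, a locator of $C$ specializes to a decoder for $C_0$.

\begin{lemma}\label{special}
Let $C_0=\ker H\ne0$ have length $m$ and correction capability $t_0$. Let $C$ be given by Theorem~\ref{main} with $\eps=1/(2m)$, and let $\mathcal L$ be any general error locator polynomial of $C$. For each $i$ there is a polynomial $F_i\in E[T_1,\dots,T_m]$ such that, for all $w\in\FF_q^m$ with $\wt(w)\le t_0$,
\[
F_i(Hw)=0\iff w_i\neq0 .
\]
It is obtained from $\mathcal L$ by replacing each variable with a constant or with a constant multiple of some $T_\rho$.
\end{lemma}

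\begin{proof}
Let $\wt(w)\le t_0$. Since $\eps(4t_0+1)<1$, we have
\[
2\wt(\Phi(w))\le2(1+\eps)Wt_0<(1-\eps)W(2t_0+1)\le d(C).
\]
So $\Phi(w)$ is a correctable error for $C$. We substitute for the variables $S$ the multiples of the $T_\rho$ given by part 4.\ of Theorem~\ref{main}, and we set $X=\omega_i$. By Definition~\ref{locator}, the result vanishes at $Hw$ exactly when $\Phi(w)(\omega_i)\neq0$, that is, when $w_i\ne0$.
\end{proof}

\begin{theorem}\label{circuits}
Suppose that every cyclic code of primitive length $n$ over $\FF_q$ has a general error locator polynomial computed by an arithmetic circuit over $\FF_{n+1}$ of size polynomial in $n$. Then every linear code of length $m$ over $\FF_q$ can be decoded, up to its correction capability, by a Boolean circuit of size polynomial in $m$.

More generally, all cyclic codes over $\FF_q$ have decoding circuits of polynomial size if and only if all linear codes over $\FF_q$ do.
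\end{theorem}

\begin{proof}
The polynomials $F_i$ of Lemma~\ref{special} have circuits of polynomial size over a field of polynomial size. Evaluating them gives the error positions. The error values then come from a linear system, whose solution is unique because $t_0<d(C_0)$.

For the second claim, note that $C$ and $\Phi$ depend only on $H$. If $C_0$ has the received word $w+c_0$, with $c_0\in C_0$ and $\wt(w)\le t_0$, then a decoder for $C$ applied to $\Phi(w+c_0)$ returns the error $\Phi(w)$. We read $w$ at the locations $\omega_i$. The converse is trivial.
\end{proof}

When sparsity is measured by the number of monomials, no assumption is needed.

\begin{theorem}\label{dense}
For every $\FF_q$ there are $c>0$ and infinitely many cyclic codes over $\FF_q$ such that every general error locator polynomial of such a code has at least $2^{n^c}$ monomials, where $n$ is the length.
\end{theorem}

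\begin{proof}
Let $m=2t+1$ and let $C_0$ be the repetition code, with $(Hw)_\rho=w_\rho-w_m$ for $\rho<m$ and a zero last row. Let $C$, $\mathcal L$ and $F_m$ be as in Lemma~\ref{special}, and let $\xi\in\{0,1\}^{2t}$.

If $\wt(\xi)\le t$, then $(\xi,0)=Hw$ for $w=(\xi,0)$, and so $F_m(\xi,0)\neq0$. If $\wt(\xi)>t$, then $(\xi,0)=Hw$ for $w=(\xi_1-1,\dots,\xi_{2t}-1,-1)$. This word has weight at most $t$ and $w_m\neq0$, so $F_m(\xi,0)=0$.

In $F_m$ we now set $T_{t+1}=\dots=T_{2t}=1$ and $T_m=0$, and we replace every positive power of each remaining variable by its first power. The result is a multilinear polynomial in $T_1,\dots,T_t$ which, on $\{0,1\}^t$, is nonzero only at the origin. So it is a nonzero multiple of $\prod_{\rho=1}^t(1-T_\rho)$, and it has $2^t$ monomials. None of the substitutions that led to it from $\mathcal L$ can increase the number of monomials. Hence $\mathcal L$ has at least $2^t$ monomials, while $n$ is polynomial in $t$.
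\end{proof}

\section{Families of affine--variety codes}\label{families}

Let $I$ be the ideal of the rational points of an affine variety, and let $L$ be a space of polynomials. The affine--variety code $C(I,L)$ consists of the evaluations of $L$ at these points, and $C^\perp(I,L)$ is its dual \cite{FL}. Every linear code has this form, so one may hope for better behaviour when the variety is a good curve and $L$ is spanned by monomials, as in the Hermitian examples of \cite{MOS}. These two conditions alone are not enough.

\begin{corollary}\label{hermitian}
Fix $q$ and $0<\theta\le1/2$. Then $\BDD_\theta$ is NP-hard, under randomized reductions, for the codes $C^\perp(I,L)$ over $\FF_{\bar q^2}$, where $\bar q$ ranges over the powers of $q$, $I$ is the ideal of the rational points of the Hermitian curve $x^{\bar q+1}=y^{\bar q}+y$, and $L$ is spanned by monomials.
\end{corollary}

\begin{proof}
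By decreasing $\theta$ we may assume that it is rational. Let $C$ be a cyclic code produced in the proof of Theorem~\ref{bdd}, and put $\bar q=Q^6$, so that $E=\FF_{\bar q^2}$. By \eqref{expand}, the $E$-span of $C$ is spanned by the functions $\omega\mapsto\omega^a$, for $a$ in a set $\mathcal A\subseteq\{1,\dots,n-1\}$.

Let $L_0$ be the span of the monomials $x^a$ with $a\in\mathcal A$. The curve has $\bar q$ points above every $x\in E$. So $C(I,L_0)$ is obtained from the $E$-span of $C$ by repeating each coordinate $\bar q$ times and appending $\bar q$ zero coordinates. We do the same to the received word, and we multiply the radius by $\bar q$. By Fact~\ref{scalars}, the minimum distance and the distance of the word from the code are both multiplied exactly by $\bar q$. So the new instance is equivalent to the old one.

It remains to write $C(I,L_0)$ as a dual code. The monomials $x^{a'}y^b$, with $0\le a'\le n$ and $0\le b<\bar q$, form a basis of the functions on the $\bar q^3$ points. By Newton's identities, the sum of $y^b$ over the points above a given $x$ is $0$ for $b<\bar q-1$ and is $1$ for $b=\bar q-1$. So $x^a$, with $a\in\mathcal A$, is orthogonal to every basis monomial except $x^{n-a}y^{\bar q-1}$. Let $L$ be spanned by the basis monomials other than these $|\mathcal A|$ exceptions. Comparing dimensions gives $C(I,L_0)=C^\perp(I,L)$.
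\end{proof}

The classical Hermitian codes use all monomials up to a given weighted degree. Corollary~\ref{hermitian} says nothing against them. It shows that an efficient decoder must use something about the set of defining monomials, as well as the curve.

\section{Conclusions and open problems}\label{conc}

Two difficulties of decoding by locators are singled out in \cite{MOS}: the locator may be hard to compute, and it may be too dense to use. Both already occur for cyclic codes. By Theorem~\ref{bdd}, unless $\mathrm{NP}=\mathrm{RP}$, no polynomial-time method produces an efficiently evaluable locator for every cyclic code. By Theorem~\ref{dense}, some cyclic codes have no sparse locator at all.

For locators given by circuits, with unlimited time to find them, we have not proved an unconditional lower bound. Theorem~\ref{circuits} shows instead that small circuits of this kind would give small decoders for every linear code. Our results concern the worst case, and they leave room for small locators in special families.

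Our lengths are highly composite, and the polynomial in Theorem~\ref{main} has a large degree. This suggests the first two problems below.

\begin{problem}
To decide whether Theorem~\ref{main} holds for cyclic codes of prime length over a fixed field.
\end{problem}

\begin{problem}
To find the least possible growth of $n$ in Theorem~\ref{main}, and the best exponent in Corollary~\ref{approx}.
\end{problem}

\begin{problem}
To determine whether quadratic residue codes have general error locator polynomials computed by circuits of polynomial size.
\end{problem}

\begin{problem}
To determine the least number of monomials in the locators of BCH codes and of classical Hermitian codes, as the correction capability grows.
\end{problem}

\end{document}
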